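# Chromatic splitting holds in a stable range

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ and height $t$, we prove that $L_t\mathbb S_p\to L_tL_{K(n)}\mathbb S$ splits for all large $n$. Hence every $p$-completed finite spectrum is a retract of the product of its $K(n)$-localisations. We also show that, in a range of degrees growing linearly with $n$, the cohomology of the Morava stabiliser group with Lubin–Tate coefficients is the Adams–Novikov $E_2$-term tensored with its cohomology with constant coefficients. The main tool is a Lefschetz theorem for the stack of one-dimensional $p$-divisible groups.

## 1. Introduction

Strickland and Bellumat [SB] study composites of chromatic localisations, with Hopkins' chromatic splitting conjecture as the intended application. The weak form of that conjecture says that
$$L_{n-1}\mathbb S_p\longrightarrow L_{n-1}L_{K(n)}\mathbb S$$
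has a retraction. Its principal consequence [Ho] is that a $p$-completed finite spectrum is a retract of the product of its $K(n)$-localisations. We prove this consequence unconditionally.

**Previous results.** The weak conjecture holds for $n\le2$ [SY, GHM, BGH]. Barthel, Schlank, Stapleton and Weinstein [BSSW] computed $L_0L_{K(n)}\mathbb S$ for all $n$. Barthel, Mann, Ray, Schlank, Senger, Weinstein and Zhou [B+] proved that the displayed map splits after $K(n-1)$-localisation if $p-1\nmid n-1$.

I also recall that manuscripts released by OpenAI in October 2026 announce counterexamples to the strong form at height $3$ and to the weak form at heights $p$ and $p+1$, a filtered version for $p>n+1$, and degreewise finite generation of $\pi_*L_{K(n)}\mathbb S$. I quote these from memory, have not checked them, and assume none of them.

**New results.** The prime $p$ is arbitrary throughout.

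**Theorem A.** *For every $t\ge0$ there is an $N=N(p,t)$ such that $L_t\mathbb S_p\to L_tL_{K(n)}\mathbb S$ has a retraction for all $n\ge N$.*

**Corollary B.** *For every finite spectrum $X$ and every infinite set $I$ of positive integers, the map $X_p\to\prod_{n\in I}L_{K(n)}X$ has a retraction, naturally in $X$. In particular, a map of finite $p$-local spectra that is $K(n)$-locally null for infinitely many $n$ is null.*

The weak conjecture is the case $n=t+1$, which we do not claim. To my knowledge, Corollary B was open at every prime, and no splitting as in Theorem A was known for $t\ge2$.

Let $k=\overline{\mathbb F}_p$ and $\mathbb W=W(k)$. Let $\Gamma_n$ be the Honda group, $E$ the Lubin–Tate spectrum of $(k,\Gamma_n)$, and $G=G_n=\operatorname{Aut}_k(\Gamma_n)$. Let $\mathrm{Cob}^{*,2i}$ be the normalised cobar complex computing $\operatorname{Ext}^{*,2i}_{BP_*BP}(BP_*,BP_*)$.

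**Theorem C.** *Let $n\ge3s+11$.*

(a) *For every $i\in\mathbb Z$, the product map*
$$\mathrm{Cob}^{*,2i}\otimes_{\mathbb Z_{(p)}}C^*(G,\mathbb W)\longrightarrow C^*(G,\pi_{2i}E)$$
*is bijective on $H^j$ for $j\le s$, both integrally and modulo $p$.*

(b) *Every nonzero element of $\pi_*\mathbb S_{(p)}$ of Adams–Novikov filtration at most $s$ is nonzero in $\pi_*L_{K(n)}\mathbb S$.*

The case $i=0$ of (a) is the cohomological chromatic vanishing conjecture of [BGH] in degrees at most $(n-11)/3$.

Let $\mathcal M=\mathcal M_n$ be the stack over $k$ of $p$-divisible groups of dimension $1$ and height $n$. A sheaf on $\mathcal M$ can be evaluated on the universal deformation of $\Gamma_n$, which gives a $G$-module.

**Theorem D.** *For every quasi-coherent sheaf $\mathcal F$ on $\mathcal M$, the map $H^j(\mathcal M,\mathcal F)\to H^j(G,\mathcal F)$ is bijective for $j<n$ and injective for $j=n$.*

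**Sources of ideas.** The characteristic $p$ two-tower isomorphism in §3 is due to [B+]. We prove the form we need, using coordinates as in [We]. The finiteness theorem of §4 is a tool, and I claim no priority for it. As far as I recall, its strategy of combining compact supports on perfected strata with residue duality and the Cartier operator occurs in the OpenAI manuscripts.

## 2. Preliminaries

### The stack

Put $A=A_n=\pi_0E/p=k[[u_1,\dots,u_{n-1}]]$, with maximal ideal $\mathfrak m$ and universal $p$-divisible group $H$.

The map $\operatorname{Spec}A\to\mathcal M$ is affine and faithfully flat. Indeed, $\mathcal M$ is the limit of the smooth stacks of truncated groups, $A$ is versal for each of these [Il], and every geometric point occurs.

We identify a quasi-coherent sheaf on $\mathcal M$ with an $A$-module with descent datum, and call it *coherent* if the module is finitely generated. Every quasi-coherent sheaf is the union of its coherent subsheaves.

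By Kodaira–Spencer, $\Omega^{n-1}_A$ descends to $\mathcal M$. As a $G$-module it is $\omega^n$ twisted by the inverse reduced norm [GH], where $\omega$ is the line of invariant differentials. Hence $A\otimes\chi$ descends for every character $\chi:G\to\mathbb F_p^\times$.

We define $H^*(G,\mathcal F)$ by the complex $C(G^\bullet,A)\otimes_A\mathcal F$. This gives continuous cohomology for finitely generated modules and commutes with filtered colimits. Let $\mathcal K^a$ be the pushforward of the structure sheaf along $\operatorname{Spec}C(G^a,A)\to\mathcal M$. Then $\mathcal K$ is a complex of flat sheaves, and
$$R\Gamma(G,\mathcal F)=R\Gamma(\mathcal M,\mathcal F\otimes\mathcal K).$$
We use the same formula for bounded below complexes.

**Lemma 2.1.** *Let $P$ be a complex over a regular Noetherian ring. If $P\otimes^L\kappa$ is acyclic in degrees $\le s$ for every residue field $\kappa$, then so is $P\otimes^LM$ for every module $M$.*

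*Proof.* By colimits, prime filtrations and Noetherian induction, we may assume that $M$ is an integral quotient ring with fraction field $\kappa$, and that the claim holds for $\kappa/M$. Now use $0\to M\to\kappa\to\kappa/M\to0$. ∎

### Compact $p$-adic Lie groups

We use the following standard consequences of [La]. A torsion-free compact $p$-adic Lie group of dimension $d$ satisfies Poincaré duality in dimension $d$. As an open subgroup $K$ shrinks, the system $H^i(K,\mathbb F_p)$ under corestriction is pro-zero for $i\ne d$ and is a constant line for $i=d$. Admissible smooth mod $p$ representations form a Serre class and have finite-dimensional cohomology groups.

Write $M^\vee$ for the continuous $k$-dual of a finitely generated $A$-module, and $V^*$ for the dual of a vector space.

**Lemma 2.2.** *For finitely generated $M$ with continuous semilinear $G$-action, there is a natural long exact sequence*
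$$\cdots\to H^{n^2-i}(G,M^\vee)^*\to H^i(G,M)\to\widehat H^i(M)\to\cdots .$$
*For each $i$ there are arbitrarily large $j$ with natural isomorphisms $\widehat H^i(M)\cong H^j(G,M^\vee)^*$.*

*Proof.* Put $\Lambda=\mathbb F_p[[G]]$, and define $\widehat H^*$ by the cone of
$$R\mathrm{Hom}_\Lambda(\mathbb F_p,\Lambda)\otimes^L_\Lambda M\to R\mathrm{Hom}_\Lambda(\mathbb F_p,M).$$
The adjoint representation has determinant $1$, so $R\mathrm{Hom}_\Lambda(\mathbb F_p,\Lambda)=\mathbb F_p[-n^2]$. This gives the sequence, and shows that $\widehat H^i(M)=H^{n^2-i-1}(G,M^\vee)^*$ for $i\le-2$.

It remains to show that $\widehat H^*$ is periodic. Finite abelian subgroups of $G$ are cyclic. By [Qu], the cohomology ring of its normal Sylow pro-$p$ subgroup is therefore finitely generated, of Krull dimension at most one. So some $\xi\in H^{>0}(G,\mathbb F_p)$ acts bijectively on the high-degree cohomology of every simple module. The cone of $\xi$ is then a perfect complex over $\Lambda$. The displayed map becomes an equivalence when $\mathbb F_p$ is replaced by a perfect complex, so $\xi$ acts invertibly on $\widehat H^*$. ∎

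### The height strata

Fix $1\le t\le n$ and put
$$m=n-t,\quad e=m(t-1),\quad R=A/(u_1,\dots,u_{t-1}),\quad u=u_t,\quad B=R[1/u],$$
with $u_n=1$. The stratum of $\mathcal M$ where the formal group has height $t$ is the classifying stack of
$$J=\underline{\operatorname{Aut}}\big(\Gamma_t\times(\mathbb Q_p/\mathbb Z_p)^m\big)=T\rtimes K_0,$$
where $T=(T_p\Gamma_t)^m$ and $K_0=G_t\times GL_m(\mathbb Z_p)$. Let $\operatorname{Spec}\mathcal B\to\operatorname{Spec}B$ be the corresponding $J$-torsor.

A *level* is a subgroup $K\subset K_0$ that is a product of open normal uniform subgroups of the two factors. Put $J_K=T\rtimes K$ and $B_K=\mathcal B^{J_K}$, a finite étale $B$-algebra. Let $R_K$ be the normalisation of $R$ in $B_K$.

**Lemma 2.3.** *We have $\mathcal B^K=B_K^{\rm perf}$. In particular, $\mathcal B$ is perfect.*

*Proof.* The ring of Drinfeld bases of level $p^r$ is regular, with the coordinates of the basis as parameters [HT, §II.2]. Setting the first $t$ basis vectors equal to zero gives a finite $R$-algebra
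$$\Delta_r=k[[x_{r,1},\dots,x_{r,m}]].$$
The ring $\Delta_r[1/u]$ classifies maps $(\mathbb Z/p^r)^m\to H[p^r]$ inducing an isomorphism onto the étale quotient. It is purely inseparable of degree $p^{rtm}$ over the finite étale $B$-algebra $B'$ that trivialises this quotient.

The connected–étale sequence of $H[p^r]$ splits over $B'^{1/p^{rt}}$, which has the same degree. Since $\Delta_r$ is normal, $\Delta_r[1/u]=B'^{1/p^{rt}}$. Pass to the limit and use Galois descent. ∎

Write $F$ for absolute Frobenius. Representations of $T$ are torsion modules on the dual $p$-divisible group of $\Gamma_t^m$, which has dimension $e$. Thus $T$ has cohomological dimension $e$, and $H^*(T,k)$ is the exterior algebra on the Lie algebra of that dual group. The augmentation ideal of $\mathcal O(T)$ is nil, so $F$ is nilpotent on $H^{>0}(T,k)$.

Put $\Omega=\Omega^m_R$ and $\Omega_K=\Omega\otimes_RB_K$, with Cartier operator $\mathcal C$. By Lemma 2.3, the map from $\operatorname{Spec}B$ to the stratum is relatively perfect. So differential forms and $\mathcal C$ descend to the stratum. One-forms correspond to the cotangent space of $J/F(J)$, on which $T$ acts trivially. Hence $\Omega$ corresponds to a character $\lambda$ of $K_0$, which is trivial on every level.

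The map $\mathcal C:F_*\lambda\to\lambda$ is onto, so $\mathcal C$ is onto on the top cohomology $H^e(T,\lambda)$. This is a line, and we choose a generator $\theta$ with $\mathcal C\theta=\theta$. The group $K_0$ preserves $\mathbb F_p\theta$. For small $K$, the class $\theta$ comes from a $\mathcal C$-fixed class in $H^e(J_K,\lambda)$, and so gives one in $H^e(G,\Omega_K)$. The projection formula $\mathcal C(f^p\eta)=f\,\mathcal C\eta$ gives, for cup products,
$$x\theta=\mathcal C^r(F^rx\cdot\theta)\qquad(r\ge0).\tag{1}$$

**Lemma 2.4.** *Let $W$ be a bounded below complex of $J$-representations such that $H^*(T,W)\to H^*(W)$ is onto. Then $T$ acts trivially on $H^*(W)$, and multiplication by $\theta$ factors as*
$$H^j(T,W)\twoheadrightarrow H^j(W)\hookrightarrow H^{j+e}(T,W\otimes\lambda).$$

*Proof.* The image of the edge map consists of invariants, so the action is trivial. The spectral sequence $H^a(T,k)\otimes H^b(W)\Rightarrow H^{a+b}(T,W)$ is generated over $H^*(T,k)$ by permanent cycles, so it degenerates. The class $\theta$ generates its last column. ∎

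## 3. Compact supports on a perfected stratum

Assume $m\ge1$. Let $I_K$ be the radical of $(u)$ in $R_K^{\rm perf}$, and put
$$D^i_K=H^i\big(G,H^m_{\mathfrak m}(I_K)\big),\qquad \Sigma^j=\varinjlim_K\,(D_K^{n^2-e-j})^*.$$
The transition maps are dual to traces. Let $\mathfrak a$ be the kernel of the map $\mathbb F_p[G_t]\to\mathbb F_p[\mathbb F_p^\times]$ induced by the reduced norm.

**Proposition 3.1.** *Each $D_K^i$ is finite-dimensional, and $D_K^i=0$ for large $i$. We have $\dim\Sigma^0=1$ and $\Sigma^j=0$ for $0<j<n$. A power of $\mathfrak a$ kills each $\Sigma^j$.*

*Proof.* Work over $\mathbf C=\mathbb C_p^\flat$, with $\varpi=p^\flat$, and write $\approx$ for almost isomorphism. We apply $R\Gamma_c$, étale cohomology with quasi-compact supports, to partially proper locally spatial diamonds. We use its formal properties: excision, $f_!$ for partially proper étale $f$, and Hochschild–Serre for torsors under profinite groups. For bundles on the Fargues–Fontaine curve we refer to [FS, Chapter II].

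Let $\mathcal X$ be the connected perfectoid space whose $(S,S^+)$-points are the continuous $k$-algebra maps $R\to S^+$ with $u$ invertible in $S$. Let $\mathcal Z\to\mathcal X$ be the $K_0$-torsor of isomorphisms $H_S\cong\Gamma_t\times(\mathbb Q_p/\mathbb Z_p)^m$.

**Step 1: coordinates.** The ring $\Delta=\bigcup\Delta_r$ is normal and generically perfect, hence perfect. Let $\widehat\Delta$ be its completion at $\mathfrak n=(x_{1,1},\dots,x_{1,m})\supset\mathfrak m\Delta$.

We have $x_{r,i}\equiv x_{r+1,i}^{p^n}$ modulo $\mathfrak m x_{r+1,i}$. So the limits $\xi_i=\lim_r x_{r,i}^{p^{nr}}$ exist, and $\xi_i^{1/p^{nr}}\equiv x_{r,i}$ modulo $\mathfrak n$. Nakayama's lemma gives
$$\mathfrak n\Delta_r=(x_{r,i}^{p^{n(r-1)}})_i,\qquad \mathfrak n\widehat\Delta=(\xi_i^{1/p^n})_i .$$
Hence $k[[\xi_1^{1/p^\infty},\dots,\xi_m^{1/p^\infty}]]\to\widehat\Delta$ is an isomorphism modulo $(\xi_i^{1/p^n})_i$. Applying powers of Frobenius shows that it is an isomorphism.

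The $\xi_i$ are the coordinates of the Tate vectors in the universal cover $\widetilde H=\widetilde\Gamma_n=H^0(\mathcal O(1/n))$ [SW]. At a geometric point these vectors generate the Tate module, so they are independent exactly when $u\ne0$. Thus $\mathcal Z/G_t$ is the space of $\mathbb Q_p$-independent $m$-tuples of sections of $\mathcal O(1/n)$.

**Step 2: the two towers.** Such a tuple defines a subbundle $\mathcal O^m\subset\mathcal O(1/n)$. Indeed, at a geometric point the saturation of its image has nonnegative slopes and rank less than $n$. By stability it is a trivial bundle, and independence forces its rank to be $m$. The quotient has positive slopes, degree $1$ and rank $t$, so it is $\mathcal O(1/t)$.

A point of $\mathcal Z$ also gives a homomorphism $\phi=\sum c_iX^i:H_S\to\Gamma_t$. Comparing coefficients of $X^{ip^t}$ in $\phi([p]X)=\phi(X)^{p^t}$ shows inductively that $c_i\in S^+$. So $\phi$ is defined over $S^+$. It induces a pointwise nonzero map $\mathcal O(1/n)\to\mathcal O(1/t)$ that kills $\mathcal O^m$. By stability we obtain an exact sequence
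$$0\to\mathcal O^m\to\mathcal O(1/n)\to\mathcal O(1/t)\to0.\tag{2}$$
The valuation of its determinant is locally constant and $K_0$-invariant, hence constant. So $\mathcal Z$ maps to the space of sequences (2) with this valuation. This is a map of $G_t$-torsors over the same base, hence an isomorphism.

Let $N$ be the Banach–Colmez space $\operatorname{Ext}^1(\mathcal O(1/t),\mathcal O)$. An extension of $\mathcal O(1/t)$ by $\mathcal O^m$ has nonnegative slopes and degree $1$. It is therefore $\mathcal O(1/n)$ exactly when it has no quotient $\mathcal O$, that is, when its $m$ classes are independent. Consequently
$$\mathcal Z/G=\mathcal Y_m:=\{\text{$\mathbb Q_p$-independent tuples in }N^m\}.$$

**Step 3: the first tower.** Let $R'$ be $R_K$ or $R_K/u$, and let $\mathcal D$ be the perfectoid space of continuous maps $R'\to S^+$. We claim that
$$R\Gamma_c(\mathcal D,\mathcal O^+/\varpi)\approx R\Gamma_{\mathfrak m}(R'^{\rm perf})\otimes_k\mathcal O_{\mathbf C}/\varpi .$$
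Let $Q$ be the $\varpi$-completion of $R'^{\rm perf}\otimes_k\mathcal O_{\mathbf C}$, and choose generators $f_i$ of $\mathfrak m$. Then $\mathcal D$ is open in the affinoid perfectoid space of $Q$. As $\epsilon\to0$, the closed sets $\{|f_i|<|\varpi^\epsilon|\text{ for all }i\}$ are cofinal among its quasi-compact supports.

Compute cohomology with these supports using the rational sets $|f_i|\ge|\varpi^\epsilon|$, which cover the complement. By [Sc1, §§6–7], each has almost no higher cohomology, and has sections almost $Q[(\varpi^\epsilon/f_i)^{1/p^\infty}]/\varpi$. The colimit over $\epsilon$ is almost $Q[1/f_i]/\varpi$, and similarly on intersections. We obtain the Čech complex for local cohomology, which proves the claim. Comparing two generating sets with their union shows that the identification is natural.

By excision, the same formula holds for $\mathcal Z/K$ and $I_K$. For $i<m$, a power of $u$ kills $H^i_{\mathfrak m}(uR_K)$, because $B_K$ is locally free over $B$. Since $F^r:uR_K\to uR_K$ factors through $u^{p^r}R_K$, we get $H^i_{\mathfrak m}(I_K)=0$. Hochschild–Serre for the two towers now gives
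$$D^i_K\otimes_k\mathcal O_{\mathbf C}/\varpi\approx H^{i+m}\big(K,R\Gamma_c(\mathcal Y_m,\mathcal O^+/\varpi)\big).\tag{3}$$
This is $K_0$-equivariant. Traces correspond to corestrictions, as both are induced by sums over cosets.

**Step 4: the second tower.** Call a space *good* if $R\Gamma_c(\mathbb F_p)\otimes\mathcal O_{\mathbf C}/\varpi\approx R\Gamma_c(\mathcal O^+/\varpi)$. Primitive comparison for projective spaces [Sc2] shows that $\mathbb A^r_{\mathbb C_p}$ is good, with $R\Gamma_c(\mathbb A^r,\mathbb F_p)=\mathbb F_p[-2r]$.

We have $N^r=\mathbb A^r/V$ with $V=\mathbb Q_{p^t}^r$ [FS, B+]. Write $V$ as an increasing union of lattices $V_a$, and let $f_a:\mathbb A^r/V_a\to N^r$ be the étale projection. Stalkwise, $\varinjlim f_{a!}\mathbb F_p=\mathbb F_p$. So for both coefficient sheaves, $R\Gamma_c(N^r)$ is the colimit of $R\Gamma(V_a,R\Gamma_c(\mathbb A^r))$ along corestrictions. Thus $N^r$ is good, and its $\mathbb F_p$-cohomology is a line in degree $r(t+2)$.

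Stratify $N^m=\operatorname{Hom}(\mathbb Q_p^m,N)$ by rank. Consider pairs consisting of an $r$-dimensional quotient of $\mathbb Q_p^m$ and a map from it to $N$. They form a closed subspace of the product of $N^m$ with a profinite Grassmannian. This subspace maps properly onto the locus of rank $\le r$, and isomorphically over the locus of rank $r$. So the rank $r$ stratum is $GL_m(\mathbb Z_p)\times^{P_r}\mathcal Y_r$, where $P_r$ is parabolic of codimension $r(m-r)$.

By excision and induction on $m$, the space $\mathcal Y_m$ is good. Moreover, $R\Gamma_c(\mathcal Y_m,\mathbb F_p)$ lies in degrees $\le m(t+2)$ and is a finite extension of shifts of representations
$$\chi\boxtimes\operatorname{Ind}_P^{GL_m(\mathbb Z_p)}\psi,\tag{4}$$
with $P$ parabolic and $\chi,\psi$ characters of $G_t,P$ valued in $\mathbb F_p^\times$.

**Step 5: conclusion.** Dimensions of $k$-vector spaces, and vanishing of maps between them, are detected by the associated almost $\mathcal O_{\mathbf C}/\varpi$-modules. By (3) we may therefore replace $D^i_K$ by $H^{i+m}(K,R\Gamma_c(\mathcal Y_m,k))$.

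Finiteness and boundedness follow from (4) and Shapiro's lemma. Along corestrictions, only the top cohomology of $K\cap G_t$ survives, and $G_t$ acts on it by an $\mathbb F_p^\times$-valued character. This gives the assertion about $\mathfrak a$.

The contribution of $N^m$ has top degree
$$\tau=m(t+2)+t^2+m^2=n^2-e+m.$$
Along corestrictions it leaves only a line in that degree. The stratum of rank $r=m-c$, where $1\le c\le m$, contributes to the $K$-cohomology of $R\Gamma_c(\mathcal Y_m)$ in degrees at most
$$1+r(t+2)+t^2+m^2-rc=\tau+1-c(n+2-c)\le\tau-n.$$
This gives the assertions about $\Sigma^j$ for $j<n$. ∎

## 4. Finiteness

**Theorem 4.1.** *For coherent $\mathcal F$ on $\mathcal M$, the groups $H^i(G,R\Gamma_{\mathfrak m}\mathcal F)$, $H^i(G,\mathcal F^\vee)$ and $H^i(G,\mathcal F)$ are finite-dimensional.*

*Proof.* Local duality gives $\mathcal F^\vee=R\Gamma_{\mathfrak m}R\mathcal Hom(\mathcal F,\Omega_A^{n-1})[n-1]$. So the first assertion implies the second, and Lemma 2.2 then gives the third.

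We prove the first for sheaves supported in height $\ge t$, by descending induction on $t$. The case $t=n$ concerns finite-dimensional representations and is clear. Let $t<n$. By filtering, we may assume that $\mathcal F$ is an $R$-module. By induction, we may then assume that it is a coherent lattice in $\mathcal V=(\mathcal B\otimes V)^J$, for a finite-dimensional representation $V$ of $J$.

**Step 1: a complex measuring the failure of finiteness.** The functor $\mathfrak q(U)=U^{**}/U$ on vector spaces is exact and kills precisely the finite-dimensional spaces. For any representation $V$, put
$$\mathsf W(V)=\varinjlim_{L\subset\mathcal V}\ \mathfrak q\,C^*\big(G,H^m_{\mathfrak m}(L)\big),$$
where $L$ runs over coherent subsheaves. These are cofinal among the finitely generated $G$-stable $R$-submodules.

If $V$ is finite-dimensional and $L$ is a lattice, a power of $u$ kills $H^{<m}_{\mathfrak m}(L)$. So the system $H^{<m}_{\mathfrak m}(u^{-a}L)$ is ind-zero, and $\mathsf W$ is exact in each degree. The induction hypothesis gives, for every coherent lattice $L$,
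$$H^j\mathsf W(V)=\mathfrak q\,H^{j+m}(G,R\Gamma_{\mathfrak m}L).\tag{5}$$

The functor $\mathsf W$ is $k$-linear and preserves filtered colimits. Thus $W=\mathsf W(\mathcal O(J))$ is a complex of $J$-representations in degrees $\ge0$, with a compatible Frobenius. Applying $\mathsf W$ to the cobar resolution of $V$ gives $\mathsf W(V)\simeq R\Gamma(J,W\otimes V)$. It therefore suffices to show that $W$ is acyclic. By Lemma 2.3,
$$H^j(K,W)=\varinjlim_F H^j(J_K,W).\tag{6}$$

**Step 2: the map $H^j(T,W)\to H^j(W)$ is onto.** We induct on $j$, so we may assume that $T$ acts trivially on $H^b(W)$ for $b<j$.

Frobenius is nilpotent on $H^{>0}(T,k)$. By Hochschild–Serre, a power of $F$ therefore kills the kernel and cokernel of $H^a(J_K,H^bW)\to H^a(K,H^bW)$ for $b<j$. The same follows for $\tau_{<j}W$ in each degree. Also, $H^0(J_K,H^jW)$ injects into $H^0(K,H^jW)$. Hence some power $F^a$ kills the kernel of
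$$H^j(J_K,W)\to H^j(K,W).\tag{7}$$

Choose a coherent lattice $L\subset uR_K$ in $B_K$ with $F(L)\subset L$. Any coherent lattice multiplied by a large power of $u$ will do. Then $\varinjlim_FL=I_K$. For $U=H^{j+m}(G,R\Gamma_{\mathfrak m}L)$ we have
$$\mathfrak qU=H^j(J_K,W),\qquad \varinjlim_FU=D_K^j.$$
By Proposition 3.1, $F$ is locally nilpotent on a subspace of finite codimension in $U$.

By the choice of $a$, Frobenius is injective on $F^a\mathfrak qU=\mathfrak q(F^aU)$. So it has finite-dimensional kernel on $F^aU$. A locally nilpotent semilinear operator with finite-dimensional kernel has finite-dimensional cokernel: on each finite-dimensional space $\ker F^r$, its kernel and cokernel have equal dimension. Thus $F$ is bijective on $F^a\mathfrak qU$, and (7) is onto by (6). The colimit over $K$ completes the induction.

**Step 3: the class $\theta$ acts as zero.** The lattices $L'=u^{-c}\operatorname{Hom}_R(R_K,\Omega)$, for $c\ge0$, are $\mathcal C$-stable and exhaust $\Omega_K$. For large $c$, the class $\theta$ has a $\mathcal C$-fixed lift in $H^e(G,L')$. Consider multiplication by this lift:
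$$H^{j+m}(G,R\Gamma_{\mathfrak m}L)\longrightarrow H^{j+e}\big(G,H^m_{\mathfrak m}(L')\big).$$
By (1) it kills every element killed by a power of $F$. It therefore has finite rank, and $\mathfrak q$ sends it to zero.

So $\theta$ annihilates $H^j(J_K,W)$ for all small $K$, and hence annihilates $H^j(T,W)$. Step 2 and Lemma 2.4 give $H^j(W)=0$. ∎

## 5. The Lefschetz theorem

Put $\Pi_t^j=H^j(G,\mathcal B)$. These are the cohomology sheaves of $\mathcal K$ restricted to the stratum of height $t$.

**Proposition 5.1.** *We have $\Pi^0_t=k$ and $\Pi^j_t=0$ for $0<j<n$. For every $j$, the group $T$ acts trivially on $\Pi^j_t$, and $\Pi^j_t$ has a finite filtration with quotients $\chi\boxtimes\rho$, where $\chi:G_t\to\mathbb F_p^\times$ and $\rho$ is an admissible representation of $GL_m(\mathbb Z_p)$.*

*Proof.* We use descending induction on $t$. For $t=n$, the ring $\mathcal B$ consists of the locally constant functions on $G$, and the claim is clear. Let $t<n$, and choose $L\subset B_K$ as in §4.

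**Step 1: each $H^j(G,B_K)$ is finite-dimensional.** By Theorem 4.1 it suffices to treat $B_K/L$. Filtering by supports, it suffices to prove degreewise finiteness of
$$R\Gamma_Z(\mathcal M^{\le t'},L\otimes\mathcal K),\qquad t<t'\le n.$$
Here $\mathcal M^{\le t'}$ is the open locus of formal height at most $t'$, and $Z$ is its closed stratum. Put $m'=n-t'$.

The algebras $\mathcal K^a$ are relatively perfect on $Z$, by Lemma 2.3. By flatness they are relatively perfect on every infinitesimal neighbourhood of $Z$. A large power of Frobenius on such a neighbourhood factors through $Z$, so there $\mathcal K$ is pulled back from $\mathcal K|_Z$.

By induction, each $\Pi^j_{t'}$ is a representation of $G_{t'}\times GL_{m'}(\mathbb Z_p)$, with bijective Frobenius. Torsors under this group extend uniquely over nilpotent thickenings, and we also write $\Pi^j_{t'}$ for the associated sheaf on the thickenings. It follows that
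$$\mathcal H^j(\mathcal N\otimes\mathcal K)=\mathcal N\otimes\Pi^j_{t'}$$
for every sheaf $\mathcal N$ supported on $Z$. We are reduced to showing that $R\Gamma_Z(\mathcal M^{\le t'},L\otimes\chi\otimes\rho)$ is degreewise finite.

Let $\mathcal E$ be the stack of extensions of an étale $p$-divisible group of height $m'$ by some $H'\in\mathcal M_{t'}$. It has projections
$$\mathcal M_{t'}\xleftarrow{\ \alpha\ }\mathcal E\xrightarrow{\ \beta\ }\mathcal M^{\le t'} .$$
The connected–étale sequence shows that $\beta$ is an isomorphism over every infinitesimal neighbourhood of $Z$. It is flat, by the local criterion applied to truncations. Our complex is therefore
$$R\Gamma\Big(G_{t'},\,R\Gamma_{\mathfrak m}\big(\chi\otimes R\alpha_*(\beta^*L\otimes\rho)\big)\Big).$$
By Theorem 4.1 at height $t'$, it suffices that each $R^i\alpha_*(\beta^*L\otimes\rho)$ be coherent.

Over $A_{t'}$, the stack $\mathcal E$ is the classifying stack of $(T_pH')^{m'}\rtimes GL_{m'}(\mathbb Z_p)$. Since $t'\ge2$, the dual of $H'^{m'}$ is a formal group, whose coordinate ring is a power series ring over $A_{t'}$. Representations of $(T_pH')^{m'}$ are the modules over this Noetherian ring supported on the union of the $p^r$-torsion subschemes. This class is closed under injective hulls. So group cohomology is Ext over that ring, and it preserves finite generation over $A_{t'}$.

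The group $GL_{m'}(\mathbb Z_p)$ acts on each resulting module through a finite quotient, and $\rho$ is admissible. Coherence follows.

**Step 2: the action of $T$.** Now let $W=C^*(G,\mathcal B)$. The space $H^j(J_K,W)=H^j(G,B_K)$ is finite-dimensional, so it surjects onto its Frobenius colimit $H^j(K,W)$. Taking the colimit over $K$ shows that Lemma 2.4 applies. Thus $T$ acts trivially on $\Pi^j_t$, and we have a $K_0$-equivariant injection
$$\Pi^j_t\otimes\mathbb F_p\theta\hookrightarrow\varinjlim_KH^{j+e}(G,\Omega_K).\tag{8}$$
The spectral sequence $H^a(K,\Pi^b_t)\Rightarrow H^{a+b}(K,W)$ shows, by induction on $b$, that each $\Pi^b_t$ is admissible.

**Step 3: duality.** For a finite-dimensional space $U$ with a semilinear operator $\mathcal C$, put $U^{\rm st}=\bigcap_r\mathcal C^rU$. This is an exact functor.

The coherent lattices $M_a=\operatorname{Hom}_R(u^aL,\Omega)$ exhaust $\Omega_K$. Residue duality identifies $M_a^\vee$ with $H^m_{\mathfrak m}(u^aL)$, and $\mathcal C$ with the transpose of $F$. By Theorem 4.1 the groups in Lemma 2.2 for $M_a$ are finite-dimensional, and
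$$\big(H^i(G,M_a^\vee)^*\big)^{\rm st}=(D^i_K)^* .$$
This vanishes for large $i$, so $\widehat H^*(M_a)^{\rm st}=0$. Hence $H^i(G,M_a)^{\rm st}=(D_K^{n^2-i})^*$ for all $a$.

The group $H^i(G,\Omega_K)\cong H^i(G,B_K)$ is finite-dimensional by Step 1. Passing to the colimit over $a$ therefore gives
$$H^i(G,\Omega_K)^{\rm st}=(D_K^{n^2-i})^*.$$
Under this identification, pullback of forms is dual to trace.

By (1), the image of (8) lies in the stable parts. So $\Pi^j_t\otimes\mathbb F_p\theta$ embeds in $\Sigma^j$. Proposition 3.1 gives the vanishing, and gives $\Pi^0_t=k$ because $\Pi^0_t$ contains the constants. The kernels of the powers of $\mathfrak a$, split into isotypic parts, give the filtration. ∎

**Proof of Theorem D.** By Proposition 5.1, every fibre of the cone of $\mathcal O\to\mathcal K$ is acyclic in degrees $<n$. By Lemma 2.1, for every $\mathcal F$,
$$\operatorname{cone}(\mathcal F\to\mathcal F\otimes\mathcal K)\ \text{ is acyclic in degrees }<n.\tag{9}$$
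Apply $R\Gamma(\mathcal M,-)$. ∎

## 6. From $p$-divisible groups to formal groups

Let $\mathfrak M$ be the stack of one-dimensional formal groups over $k$, and let $f:\mathcal M\to\mathfrak M$ be the natural flat map. Put $\mathcal R=f_*\mathcal K$. Its terms are flat, and $\mathcal R=Rf_*\mathcal K$, because $\operatorname{Spec}C(G^a,A)\to\mathfrak M$ is affine and flat.

We use two theorems about the homology of $GL_m(\mathbb Z/p^r)$ with coefficients in the $b$-th exterior power of a fixed number of copies of the standard mod $p$ representation.

* In degree $a$, it is independent of $m$ for $m\ge2(a+b)+3$ (twisted stability [vdK]; see also [RW]).
* For $b>0$, its stable value is zero (Betley [Be]).

Dualise and take the colimit over $r$. Inverse transposition gives the same statements for the dual representation. With the description of $H^*(T,k)$ in §2, we obtain
$$H^j(T\rtimes GL_m(\mathbb Z_p),k)\xrightarrow{\sim}H^j(GL_m(\mathbb Z_p),k)\xleftarrow{\sim}H^j(GL_{m+1}(\mathbb Z_p),k)\tag{10}$$
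for $m\ge2j+3$.

**Proposition 6.1.** *Suppose $h\ge q+3$ and $n\ge h+2q+5$. For every quasi-coherent $\mathcal F$ on $\mathfrak M^{\le h}$, the map*
$$C^*(G,k)\otimes_k\mathcal F\to\mathcal R\otimes\mathcal F$$
*is bijective on cohomology sheaves in degrees $\le q$.*

*Proof.* By (9), we may compute the cohomology sheaves of the target in these degrees using $Rf_*\mathcal O$ in place of $\mathcal R$. The Čech complex of $\operatorname{Spec}A\to\mathcal M$ represents $Rf_*\mathcal O$ by flat sheaves, compatibly with base change. Its fibre at height $t$ is $R\Gamma(T\rtimes GL_{n-t}(\mathbb Z_p),k)$.

Pull back along the faithfully flat map $\operatorname{Spec}A_h\to\mathfrak M^{\le h}$. Adding an étale group of height $n-h$ to the universal group over $A_h$ gives a Frobenius-compatible map
$$(Rf_*\mathcal O)_{A_h}\to A_h\otimes_kR\Gamma(GL_{n-h}(\mathbb Z_p),k).$$
On each geometric fibre it is a composite of the restrictions in (10), hence bijective in degrees $\le q+1$. Apply Lemma 2.1 to its cone. For $j\le q$, the sheaf $\mathcal V^j=R^jf_*\mathcal O$ on $\mathfrak M^{\le h}$ is then a vector bundle, with
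$$\mathcal H^j(\mathcal R\otimes\mathcal F)=\mathcal V^j\otimes\mathcal F,\qquad \mathcal V^j_{A_h}=A_h\otimes_{\mathbb F_p}H^j(GL_{n-h}(\mathbb Z_p),\mathbb F_p).$$

This bundle is trivial. At height one its fibre is $H^j(GL_{n-1}(\mathbb Z_p),k)$, with trivial $G_1$-action. So on that open stratum it has a basis of Frobenius-fixed sections. Over the domain $A_h[1/u_1]$ these sections have coordinates in $\mathbb F_p$. They therefore extend to a basis over $A_h$, and hence over $\mathfrak M^{\le h}$.

We have $R\Gamma(\mathfrak M,\mathcal O)=k$, since the normalised cobar complex is trivial in internal degree zero. The complements of $\mathfrak M^{\le h}$ and $\mathcal M^{\le h}$ are cut out by regular sequences of length $h$. Removing them does not change the cohomology of flat sheaves in degrees $\le h-2$. Since $q+1\le h-2$, the Leray spectral sequence and Theorem D give
$$H^0(\mathfrak M^{\le h},\mathcal V^j)=H^j(\mathcal M^{\le h},\mathcal O)=H^j(\mathcal M,\mathcal O)=H^j(G,A).$$

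In particular, Frobenius is bijective on $H^j(G,A)=H^j(G,k)\oplus H^j(G,\mathfrak m)$. It is nilpotent on the finite-dimensional space $H^j(G,\mathfrak m)=\varprojlim_aH^j(G,\mathfrak m/\mathfrak m^a)$, so that summand vanishes. Thus $H^j(G,k)\otimes\mathcal O\to\mathcal V^j$ is an isomorphism. ∎

**Proof of Theorem C(a).** Take $q=s+1$, $h=s+4$ and $\mathcal F=\omega^i$. Modulo $p$, the product map is $R\Gamma(\mathfrak M,-)$ applied to $C^*(G,k)\otimes\omega^i\to\mathcal R\otimes\omega^i$. In degrees $\le h-2$ we may restrict to $\mathfrak M^{\le h}$. Proposition 6.1 then gives bijectivity modulo $p$ in degrees $\le s+1$.

The integral cone is thus acyclic modulo $p$ in degrees $\le s$. It is derived $p$-complete, because $\mathrm{Cob}^{*,2i}$ is a finite complex of finitely generated free modules. So it is acyclic in degrees $\le s$. ∎

## 7. The splitting

Let $k^a$ be the perfect ring of locally constant functions $G^a\to k$. Let $\mathbb S^{(a)}$ be its spherical Witt vectors, and let $E^a$ be the Lubin–Tate spectrum of $(k^a,\Gamma_n)$. The functoriality of these constructions [Lu, §5] and the action of $G$ on $\Gamma_n$ give a map of cosimplicial $\mathbb E_\infty$-rings
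$$\mathbb S^{(\bullet)}\to E^\bullet .$$
Here $\mathbb S^{(a)}$ is a Moore spectrum for the torsion-free group $C(G^a,\mathbb W)$. The spectrum $E^a$ is $K(n)$-local and Landweber exact, with $\pi_*E^a=C(G^a,\pi_*E)$.

Evaluation at the identity maps $\mathbb S^{(\bullet)}$ to the constant object $\mathbb S^{(0)}$. This is a $p$-completed wedge of spheres, with the unit as a summand. So the unit has a cosimplicial retraction $\varepsilon:\mathbb S^{(\bullet)}\to\mathbb S_p$.

Let $\Phi^\bullet$ be the fibre of $\mathbb S^{(\bullet)}\to E^\bullet$. For an associative ring spectrum $Y$, put $\Xi^a=Y^{\otimes(a+1)}\otimes\Phi^a$. By naturality, for every $r$ the composite
$$\operatorname{Tot}\Phi^\bullet\to\operatorname{Tot}\mathbb S^{(\bullet)}\xrightarrow{\varepsilon}\mathbb S_p\to\operatorname{Tot}_r(Y^{\otimes(\bullet+1)})\otimes\mathbb S_p\tag{11}$$
factors through $\operatorname{Tot}\Xi^\bullet\to\operatorname{Tot}_r\Xi^\bullet$.

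**Lemma 7.1.** *If a cosimplicial spectrum $Z^\bullet$ has $H^j(\pi_*Z^\bullet)=0$ for $j\le r$, then $\operatorname{Tot}_{r+1}Z^\bullet\to\operatorname{Tot}_rZ^\bullet$ is zero on homotopy groups.*

*Proof.* An element of $\pi_*\operatorname{Tot}_{r+1}$ of filtration $j\le r$ has a $d_1$-cycle as leading term. This cycle is a boundary, so the element has filtration at least $j+1$. Repeat until the filtration exceeds $r$. ∎

**Proof of Theorem A.** Take $Y=E(t)$. By the Hopkins–Ravenel theorem [Ra, Chapter 8], $L_t\mathbb S$ is $Y$-nilpotent. So there is an $r=r(p,t)$ for which $L_t\mathbb S\to\operatorname{Tot}_r(Y^{\otimes(\bullet+1)})$ has a retraction. We show that
$$N=t+3r+14$$
works. Let $n\ge N$ and $s=r+1$.

Consider the map of complexes of flat $Y_*$-modules $Y_*\mathbb S^{(\bullet)}\to Y_*E^\bullet$, and take its fibre over an algebraically closed field $\kappa$.

* If $\kappa$ has characteristic $p$, the formal group has some height $t'\le t$. We get $\kappa\otimes_{\mathbb F_p}-$ applied to the fibre of $C^*(G,k)\otimes\mathcal O\to\mathcal R$ at $\Gamma_{t'}$. Proposition 6.1 applies with $q=s+1$ and $h=\max(t,s+4)$.
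* If $\kappa$ has characteristic zero, we get $\kappa\otimes-$ applied to $C^*(G,\mathbb W)\to\bigoplus_iC^*(G,\pi_{2i}E)$. For $i\ne0$ the cohomology is torsion, by the action of the centre. For $i=0$ the cone is acyclic in degrees $\le s$, by the proof of Theorem C(a).

In both cases the map is termwise injective, and its cokernel is acyclic in degrees $\le s$.

Lemma 2.1, applied to each two-term complex $Y_*\mathbb S^{(a)}\to Y_*E^a$, shows that this map is injective with flat cokernel $P^a$. Applied to $P^\bullet$, it shows that $P^\bullet\otimes_{Y_*}M$ is acyclic in degrees $\le s$ for every $M$.

For any spectrum $X$, flatness gives
$$\pi_{*-1}\big(Y^{\otimes(b+1)}\otimes\Phi^a\otimes X\big)=P^a\otimes_{Y_*}Y_*(Y^{\otimes b}\otimes X).$$
By Eilenberg–Zilber, $H^j(\pi_*(\Xi^\bullet\otimes X))=0$ for $j\le r+1$. By Lemma 7.1, both maps
$$\operatorname{Tot}_{r+2}\Xi^\bullet\to\operatorname{Tot}_{r+1}\Xi^\bullet\to\operatorname{Tot}_r\Xi^\bullet$$
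are phantom. A composite of two phantom maps of spectra is null [CS], so (11) is null.

By the choice of $r$, and since $L_t$ is smashing, $\operatorname{Tot}\Phi^\bullet\to L_t\mathbb S_p$ is null. So $\operatorname{Tot}\mathbb S^{(\bullet)}\xrightarrow{\varepsilon}\mathbb S_p\to L_t\mathbb S_p$ extends over $\operatorname{Tot}E^\bullet$. That spectrum is $K(n)$-local. We obtain a factorisation of the localisation map
$$\mathbb S_p\to L_{K(n)}\mathbb S\to\operatorname{Tot}E^\bullet\to L_t\mathbb S_p .$$
Applying $L_t$ gives the retraction. ∎

**Proof of Theorem C(b).** Take $Y=BP$. The maps $Y^{\otimes(b+1)}\otimes\mathbb S^{(a)}\to Y^{\otimes(b+1)}\otimes E^a$ are injective on homotopy, since they are rationally injective with torsion-free source. The two resulting double complexes compute the source and target of the product map in (a). Hence $H^j(\pi_*\Xi^\bullet)=0$ for $j\le s$. By Lemma 7.1, the map (11) with $r=s$ is zero on homotopy.

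If $x\in\pi_*\mathbb S_{(p)}$ dies in $L_{K(n)}\mathbb S$, its image in $\operatorname{Tot}\mathbb S^{(\bullet)}$ lifts to $\operatorname{Tot}\Phi^\bullet$. So $x$ dies in $\operatorname{Tot}_s(BP^{\otimes(\bullet+1)})\otimes\mathbb S_p$. As $\mathbb Z_p$ is faithfully flat over $\mathbb Z_{(p)}$, the element $x$ has Adams–Novikov filtration greater than $s$. ∎

**Proof of Corollary B.** Let $X$ be finite. The proof of chromatic convergence [Ra, §8.6] shows that, for fixed $i$, the map $\pi_iX_{(p)}\to\pi_iL_tX$ is injective for large $t$. Tensoring with $\mathbb Z_p$ gives the same statement for $X_p$. By Theorem A, the map
$$\mathbb S_p\to\prod_{n\in I}L_{K(n)}\mathbb S$$
is therefore injective on homotopy after smashing with any finite spectrum. Equivalently, the map from its fibre to $\mathbb S_p$ is phantom.

The spectrum $\mathbb S_p$ is the double Brown–Comenetz dual of $\mathbb S_{(p)}$, and every phantom map into a Brown–Comenetz dual is null [CS]. So the displayed map has a retraction. Smashing it with a finite spectrum, which commutes with products, gives the corollary. ∎
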